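# Hamilton decompositions of Kneser graphs and sparse pseudorandom graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all but finitely many Kneser graphs and bipartite Kneser graphs decompose into Hamilton cycles and at most one perfect matching. For odd graphs, this proves the decomposition conjecture of Meredith, Lloyd and Biggs in all sufficiently large cases. It also gives a Hamilton decomposition of every sufficiently large middle levels graph. The same argument decomposes every large $(N,d,\lambda)$-graph with $d/\lambda\ge N^\varepsilon$.

## 1. Introduction

For $n\ge 2k+1$, the Kneser graph $K(n,k)$ has the $k$-subsets of $[n]$ as vertices, with disjoint sets adjacent. Its bipartite double cover is the bipartite Kneser graph $H(n,k)$. The sparsest cases are the odd graph $O_k=K(2k+1,k)$ and the middle levels graph $H(2k+1,k)$. A *Hamilton decomposition* of a $d$-regular graph partitions its edges into $\lfloor d/2\rfloor$ Hamilton cycles and, if $d$ is odd, one perfect matching.

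A conjecture going back to Meredith and Lloyd [9] and Biggs [2] says that $O_k$ has a Hamilton decomposition for every $k\ge3$. It is restated as an open problem by Mütze, Nummenpalo and Walczak [12].

**Previous results.** One Hamilton cycle was found in the middle levels graphs by Mütze [11], in all $H(n,k)$ by Mütze and Su [13], in $O_k$ for $k\ge3$ in [12], and in all Kneser graphs except the Petersen graph by Merino, Mütze and Namrata [10]. Johnson and Kierstead [7] gave explicit 2-factorisations of odd graphs. To my knowledge, even two edge-disjoint Hamilton cycles were not known in all large odd graphs or middle levels graphs.

An $(N,d,\lambda)$-graph is a $d$-regular graph on $N$ vertices whose nontrivial eigenvalues have absolute value at most $\lambda$. Kühn and Osthus [8] obtained Hamilton decompositions of pseudorandom graphs of linear degree. Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov [5] found $(1-\varepsilon)d/2$ edge-disjoint Hamilton cycles when $d/\lambda\ge C(\varepsilon)$. They conjectured an exact decomposition when $d$ is even and $d/\lambda$ is at least a large constant. Bradač and Janzer [3] and Müyesser [14] proved Hamiltonicity under much weaker spectral gaps. None of these results covers $O_k$, whose degree is logarithmic in its order and which has $\lambda=d-1$.

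**Theorem 1.** There is $n_0$ such that $K(n,k)$ and $H(n,k)$ have Hamilton decompositions whenever $k\ge1$ and $n\ge\max(2k+1,n_0)$.

In particular, for $n\ge n_0$ the graph $K(n,k)$ is 1-factorisable exactly when $\binom nk$ is even. This settles Biggs's edge-colouring problem [1] for large odd graphs.

**Theorem 2.** For every $\varepsilon>0$, every sufficiently large $(N,d,\lambda)$-graph with $d/\lambda\ge N^\varepsilon$ has a Hamilton decomposition.

We do not compute $n_0$, so finitely many cases of the odd graph conjecture remain open.

**Method.** Regard the desired cycles as colours. In each colour we plant short paths, called wires, linked by switches. A switch merges two cycles of one colour and preserves the vertex sets of the cycles of every other colour. It therefore suffices to complete the colouring to a 2-factorisation in which every cycle contains a wire.

To do this exactly, we divide the colours into boundedly many groups and extend the wires until all colours in a group cover the same vertex set. The remaining edges then only have to be divided among the groups, after which König's theorem separates the colours.

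Joining the cycles of a factor by local switches is the strategy of [11, 12]. Our switches are a two-colour version of the even-cycle comparators and Hamilton routers of Hyde, Morrison, Müyesser and Pavez-Signé and of Bowtell, Montgomery, Müyesser and Pokrovskiy; see [14].

**Standard tools.** Besides the theorems of Hall and König and the inequalities of Chernoff, McDiarmid and Cheeger, we use the following.

- *Integrality.* A $[0,1]$-weighting of a bipartite graph with integer degrees can be rounded to a $0/1$-weighting with the same degrees, keeping its integer entries.
- *The local lemma*, including its conditional form [6]. If its hypothesis holds with weights $y_A$, then conditioning on avoiding all bad events multiplies the probability of an event $B$ by at most $\prod(1-y_A)^{-1}$. The product is over the bad events sharing a variable with $B$.
- *Random spanning trees* (Nash-Williams–Tutte and [4]). If every cut of a weighted multigraph has weight at least 2, there is a random spanning tree containing each edge with probability at most its weight. Its total cost $Z$, for any edge costs in $[0,a]$, satisfies $\Pr(Z\ge\tau)\le(e\,\mathbb EZ/\tau)^{\tau/a}$.

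## 2. A general theorem

Consider a sequence of $d$-regular graphs $G$ with vertex set $V$, where $|V|=N$ and $d\to\infty$. Asymptotic notation refers to this sequence and is uniform over vertices, edges, walks and colours.

The double cover $\tilde G$ has vertices $v^+,v^-$ for $v\in V$, and an edge $u^+v^-$ for each *arc*, meaning an ordered pair $(u,v)$ of adjacent vertices. We identify its edges with arcs. We write $P$ for the transition matrix of simple random walk on $G$ or $\tilde G$.

Let $\kappa$ be a parameter with
$$\kappa\le d,\qquad \log N=O(\kappa),\qquad \log d=o(\kappa).$$
A *kernel* is a nonnegative matrix $K(f,e)$, indexed by edges of $G$, that has row and column sums $O(1)$, has entries $O(1/(d\kappa))$, and vanishes unless $f,e$ are within bounded distance. Kernels are evaluated on arcs by forgetting directions. Put $\Theta(f,e)=1/d$ if $f\cap e\neq\emptyset$, and $0$ otherwise. Kernels are closed under sums, products, transposition and multiplication by $\Theta$.

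The sequence is *admissible* if the following hold for some such $\kappa$, a fixed $\ell$, and a fixed odd $L\ge3$.

**(A1)** The nontrivial eigenvalues of $P$ on $G$ have absolute value at most $1-\gamma$, where $\gamma>0$ may tend to zero. The largest entry $h$ of $P^\ell$ satisfies $h\log^2N=o(\gamma^2)$.

**(A2)** Each walk $a,u,v,b$ is assigned a random $a$–$b$ walk of length $L$, its *bypass*. Any given vertex is an interior vertex of the bypass with probability $o(1)$. If $u,v$ are fixed and $a,b$ are independent uniform neighbours of $u,v$ respectively, then the bypass is a path with probability $1-o(1)$, and its expected number of traversals of $e$ is at most $\Lambda(uv,e)$. Here $\Lambda$ is a kernel, which we may take to be symmetric.

**Theorem 3.** For all but finitely many members $G$ of an admissible sequence, both $G$ and $\tilde G$ have Hamilton decompositions.

To deduce Theorems 1 and 2, we check that any infinite sequence of counterexamples would have an admissible subsequence.

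### Kneser graphs

Put $s=n-2k$. The eigenvalues of $P$ have absolute values
$$\prod_{a=0}^{i-1}\frac{k-a}{k+s-a}\le\frac{k+1-i}{k+1}\qquad(0\le i\le k),$$
with multiplicities $\binom ni-\binom n{i-1}$. Take $\gamma=1/(k+1)$ and $\ell=18$.

The eigenvalues with $i\ge k-k^{2/3}$ have absolute value at most $2k^{-1/3}$. The others have total multiplicity at most $Ne^{-k^{1/3}/4}$. By vertex-transitivity, $h=N^{-1}\operatorname{tr}P^{18}=O(k^{-6})$. Also $h\le1/d\le2/n$, so $h=O(k^{-5}n^{-1/6})$. Since $\log N\le k\log n$, (A1) follows.

Both bypass constructions below commute with permutations of $[n]$. Edge-transitivity therefore bounds the column sums of $\Lambda$.

*Case $s<k/10$.* Given $a,u,v,b$, choose independent uniform $s$-sets $I\subseteq a\cap v$ and $J\subseteq u\cap b$. Each has at least $\kappa_0=\binom{k-s}{s}$ possible values. The bypass is
$$a,\quad [n]\setminus(a\cup J),\quad a-I+J,\quad u-J+I,\quad v-I+J,\quad b-J+I,\quad [n]\setminus(b\cup I),\quad b.$$
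Given $a,u,v,b$, each interior vertex determines $I$ or $J$. Vertices in positions of opposite parity are distinct, since they differ in at most $3s$ elements from the disjoint sets $v$ and $u$ respectively. Comparing intersections with $I$ and $J$ now shows that the bypass is a path unless $a=v$ or $b=u$.

Given $u,v$, the first step determines $(a,J)$, the last determines $(b,I)$, and every other step determines $(I,J)$. So each edge is used with probability $O(\kappa_0^{-2})$, and we take $\kappa=\kappa_0^2/d$. We have $\kappa_0\ge0.8^sd$ and $d\ge(k+1)11^{s-1}\ge11^s$. Hence $\kappa\ge\max(k/2,d^{0.8})$, as required.

*Case $s\ge k/10$.* Here $s\to\infty$. Call distinct vertices $x,y$ *close* if $|x\setminus y|\le s/2$. The closeness graph has diameter at most 21, and each of its edges lies in at least $s$ triangles. Close vertices have at least $s/2$ common neighbours in $G$. Thus any two distinct vertices are joined in $G$ by a path of length exactly 42. In particular $\log N=O(\log d)$, and we take $\kappa=d$.

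Choose a uniform vertex $y_1$ and an independent uniform arc $(y_2,y_3)$. Join $a$ to $y_1$, $y_1$ to $y_2$, and $y_3$ to $b$ by uniform paths of length 42, using a uniform closed walk if the ends coincide. With $y_2y_3$, these three pieces form the bypass.

The stabiliser of a vertex moves any other vertex in an orbit of size at least $n-k$. So a piece with one fixed end and one uniform end meets any other given vertex with probability $O(1/n)$. Applying this to each piece, conditionally on one other piece, gives the two assertions about vertices in (A2). If $a$ were uniform in $V$, each edge of the first piece would be uniform. The actual law of $a$ is at most $N/d$ times uniform, so this piece uses a given edge with probability $O(d^{-2})$. The same holds for the last piece, and the remaining edges are uniform.

### Pseudorandom graphs

Since $\lambda\ge1$, we have $d\ge N^\varepsilon$. Take $\kappa=d$, $\gamma=1/2$ and $\ell=1$. For $j\ge L_0=\lceil2/\varepsilon\rceil$, all entries of $P^j$ are $(1+o(1))/N$. Let the bypass be a uniform $a$–$b$ walk of fixed odd length $L\ge3L_0$.

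If $L-i\ge L_0$, its $i$th step is $(y,y')$ with probability at most $2P^{i-1}(a,y)/d$. Averaging over $a$ gives $2P^i(u,y)/d$. The remaining steps are symmetric, and these bounds give a kernel. Likewise, a given interior position takes a given value with probability $O(1/d)$.

Two interior positions $i<j$ coincide with probability
$$\sum_yP^i(a,y)P^{j-i}(y,y)P^{L-j}(y,b)\big/P^L(a,b)=O(1/d),$$
because one of the three exponents is at least $L_0$. This proves (A2).

The rest of the paper proves Theorem 3. The letter $C$ denotes constants depending only on the constants in the definition of admissibility. Constants implicit in $O$ and $\Omega$ may depend on any fixed parameters.

## 3. Correcting degrees

### Detours

Let $Q=w_0\dots w_j$ be a walk of bounded length $j\ge1$. Choose independent uniform neighbours $w_i'$ of $w_i$. The *detour* $D(Q)$ starts with $w_0w_0'$, follows independent bypasses of the walks $w'_{i-1},w_{i-1},w_i,w_i'$, and ends with $w_j'w_j$. Its length $jL+2$ has the parity of $j$, so detours are also defined in $\tilde G$. From (A2) we get:

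**(D1)** A given vertex is interior to $D(Q)$ with probability $O(1/\kappa)$. With probability $1-o(1)$, the interior vertices are distinct in $G$ and differ from the ends.

**(D2)** The expected number of traversals of $e$ is at most $\sum_{f\in Q}\Lambda(f,e)+(1_{w_0\in e}+1_{w_j\in e})/d$.

### Norms

For a weighting $x$ of the arcs, put
$$\partial x(u^+)=\frac1d\sum_vx(u,v),\qquad \partial x(v^-)=-\frac1d\sum_ux(u,v).$$
For a function $z$ on the vertices of $H\subseteq\tilde G$, put
$$\nabla z(u,v)=z(u^+)-z(v^-),\qquad \mathrm{TV}_H(z)=\frac1d\sum_{e\in H}|\nabla z(e)|.$$
We omit the subscript when $H=\tilde G$. For a function $\zeta$ on $V$, let $\zeta^+$ and $\zeta^-$ be its copies on the two sides of $\tilde G$, extended by zero.

The triangle inequality and Cheeger's inequality give
$$\|z-P^jz\|_1\le2j\,\mathrm{TV}(z),\qquad \|z\|_1\le4\,\mathrm{TV}(z)/\gamma\ \text{ if }\textstyle\sum z=0.\tag{1}$$
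Define
$$\|\xi\|_*=\sup\{|\langle\xi,Pz\rangle|:\textstyle\sum z=0,\ \mathrm{TV}(z)\le1\},\qquad\|\xi\|=\|\xi\|_\infty+\|\xi\|_*.$$
Writing $z=(z-P^\ell z)+P^\ell z$ shows that
$$\|\xi\|_*\le2\ell\|P\xi\|_\infty+4\|P^{\ell+1}\xi\|_\infty/\gamma.\tag{2}$$
Telescoping along bypasses gives $\nabla(Pz)(f)=\sum_e\Lambda^\circ(f,e)\nabla z(e)$ for a signed matrix with $|\Lambda^\circ|\le\Lambda$. Hence
$$\|\partial x\|_*\le\max_e\Big|\sum_fx(f)\Lambda^\circ(f,e)\Big|\le\max_e\sum_f|x(f)|\Lambda(f,e).\tag{3}$$

A subgraph $H\subseteq\tilde G$ is *$\rho$-rich* if every vertex of $\tilde G$ has at least $\rho d$ neighbours in $V(H)$, and $\Pr(D(Q)\subseteq H)\ge\rho$ for every walk $Q$ in $\tilde G$ of length 1, 2 or 3 with ends in $V(H)$. *Rich* means $\Omega(1)$-rich.

**Lemma 4 (correction).** Let $H$ be $\rho$-rich.

(a) If $\xi$ is supported on $V(H)$ and has sum zero, then $\xi=\partial\psi$ for a weighting $\psi$ of $H$ with $\|\psi\|_\infty\le C\rho^{-3}\|\xi\|$.

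(b) If $z:V(H)\to\mathbb R$ takes each of the values 0 and 1 at least $s$ times, then $\mathrm{TV}_H(z)\ge\rho^3\gamma s/C$.

*Proof.* Extend any $z$ on $V(H)$ to $\tilde G$ by giving each new vertex the average over its neighbours in $V(H)$. Then $\sum_e|\nabla z(e)|$ is at most a weighted sum of $|z(y)-z(y')|$ over $y$–$y'$ walks $Q$ as in the definition of richness, where $Q$ has weight at most $2\rho^{-2}d^{1-|Q|}$. Each such difference is at most $\rho^{-1}\mathbb E\sum_{e\in D(Q)\cap H}|\nabla z(e)|$.

Under the weights $d^{1-|Q|}$, walks through a given edge have total weight at most $C$, and walks ending at a given vertex have total weight at most $Cd$. So (D2) gives $\mathrm{TV}(z)\le C\rho^{-3}\mathrm{TV}_H(z)$.

Subtract the mean from $z$. Now (b) follows from (1). Moreover,
$$\langle\xi,z\rangle=\langle\xi,z-Pz\rangle+\langle\xi,Pz\rangle\le C\rho^{-3}\|\xi\|\,\mathrm{TV}_H(z).$$
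By linear programming duality, this inequality for all $z$ gives (a). ∎

### Sampling

Attach independent random choices to the edges of $G$ and to disjoint bounded *blocks* of vertices. Blocks are singletons unless stated otherwise. A bounded random weighting, or a random subgraph, is *local* if its value on each arc depends only on the choices at that edge and its ends. A random vertex set is *local* if membership of $v$ depends only on the choice at $v$.

**Lemma 5 (sampling).** Given $d^{O(1)}$ local weightings $x$, sets $S$ and subgraphs $H$, and boundedly many kernels $K$, some outcome satisfies all of the following.

1. Each $\partial x(v)$ is within $o(1)$ of its expectation given the choice at $v$.
2. Each $\sum_fx(f)K(f,e)$ is within $o(1)$ of its expectation, and $\|\partial(x-\mathbb Ex)\|_*=o(1)$.
3. For each walk $Q$ of bounded length, the probability that $D(Q)$ lies in $H$ and has its interior in $S$ is within $o(1)$ of its expectation given the choices at the ends of $Q$.
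4. The function $\zeta=1_S-\mathbb E1_S$ has $\|P\zeta\|_\infty=o(1)$ and $\|P^{\ell+1}\zeta\|_\infty=o(\gamma)$. Consequently $\|\zeta^\pm\|_*=o(1)$ and $|S|=\mathbb E|S|+o(\gamma N)$.

*Exact sizes.* Suppose the vertex choices are identically distributed labels in a fixed interval of integers, each label having probability $\Omega(1)$. Given $d^{O(1)}$ sets $U$ of size $\Omega(N)$, we can also find a set of *borderline* vertices such that conclusions 1–4 survive any relabelling of them. For each $U$, changing borderline labels by at most one can give the label classes in $U$ any sizes that sum to $|U|$ and are within $O(1)$ of their expectations.

*Proof.* By (2) and (3), it suffices to control the listed scalar quantities, including those in conclusion 2 with $\Lambda^\circ$ in place of $K$. Each depends on $d^{O(1)}$ choices, and each choice affects $d^{O(1)}$ quantities.

After the stated conditioning, the bounded-difference constants of each quantity have sum $O(1)$ and maximum $O(1/\kappa)$. For $P^{\ell+1}\zeta$ the maximum is $O(h)$. McDiarmid's inequality and the local lemma give an outcome with deviations $O(\sqrt{\log d/\kappa})$ and $O(\sqrt{h\log d})$ respectively.

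For exact sizes, choose $\eta=o(\gamma)$ with $\sqrt{h\log d}=o(\eta)$. Generate the labels by comparing uniform reals with thresholds, and call a vertex borderline if its real is within $\eta$ of a threshold. Require conclusions 1 and 3 for all possible labels of the conditioned vertices. For each quantity, also control the sum of its bounded-difference constants over borderline vertices. This sum has mean $O(\eta)$, so relabelling is harmless. Finally, apply the size estimate, whose error is $o(\eta N)$, to the subsets of $U$ cut out by the thresholds shifted by $\pm\eta$. It shows that the required sizes are obtained by moving each threshold by at most $\eta$. ∎

Call $S\subseteq V$ *balanced* if $\|(1_S-|S|/N)^\pm\|_*=o(1)$. Balanced sets are closed under complements and disjoint unions. By conclusion 4, they are also closed under local sampling at a constant rate.

Put $\beta(S,T)=N(1_S^+/|S|-1_T^-/|T|)$. A *regular pair* on $(S,T)$ is a rich graph $H$ on $S^+\cup T^-$, with a weighting $x:E(H)\to[1/2,2]$, such that
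$$\|\partial x-p\beta(S,T)\|=o(1)$$
for some $p$. By Lemma 4, changing $x$ by $o(1)$ makes this error zero. If $|S|=|T|$, rescaling then gives a fractional perfect matching with all weights of order $1/d$. The graph $\tilde G$ with $x=1$ is a regular pair.

**Corollary 6 (inheritance).** In a regular pair, take local sets $S'\subseteq S$ and $T'\subseteq T$, each sampled at a constant rate $\Omega(1)$, and a local subgraph $H'$ on $S'^+\cup T'^-$. Suppose that:

- for some $\theta$, given any choice placing $v$ in $V(H')$, each edge of $H$ at $v$ survives with probability $\theta/\Pr(v\in V(H'))$;
- given any choices placing its ends in $V(H')$, each walk in $H$ of length at most $3L+2$ survives with probability $\Omega(1)$, provided its interior vertices are distinct in $G$ and avoid the blocks of its ends.

Then, in an outcome given by Lemma 5, $H'$ with the restriction $x'$ of $x$ is a regular pair.

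*Proof.* Richness follows from (D1) and conclusions 3 and 4. We have $\mathbb Ex'=\theta x$, and
$$\partial x'-\theta p\beta(S',T')=\partial(x'-\theta x)+\theta\big(\partial x-p\beta(S,T)\big)+\theta p\big(\beta(S,T)-\beta(S',T')\big).$$
The right side has $*$-norm $o(1)$ by conclusions 2 and 4 and (2). The left side has supremum norm $o(1)$ by conclusion 1. ∎

## 4. Decomposition and packing lemmas

For a function $b$ on vertices of $\tilde G$, let $\hat b$ equal $b/d$ on the plus side and $-b/d$ on the minus side. A weighting has degrees $b$ exactly when $\partial x=\hat b$.

**Lemma 7 (splitting).** Fix $J$ and $\rho>0$. Let $H\subseteq\tilde G$ have an induced $\rho$-rich subgraph, its *core*, such that the other vertices are independent. Let $b_1,\dots,b_J$ be nonnegative integer functions summing to $\deg_H$, each with equal totals on the two sides.

Put $y_g(e)=b_g(v)/\deg_H(v)$ if $e$ has an end $v$ outside the core, and $y_g(e)=1/J$ otherwise. If $\|\hat b_g-\partial y_g\|\le\rho^3/(CJ)$ for all $g$, with $C$ sufficiently large, then $H$ decomposes into subgraphs with degrees $b_1,\dots,b_J$.

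*Proof.* The errors $\hat b_g-\partial y_g$ are supported on the core and add up to zero. Correct each by Lemma 4, and subtract the average correction from each. This gives weightings $x_g$ with degrees $b_g$, with $\sum_gx_g=1$, and with $x_g\ge1/(2J)$ on the core.

At each non-core vertex, distribute its edges uniformly at random subject to the quotas $b_g$. Put each core edge into one of the reservoirs $R_1,\dots,R_{J-1}$ with probability $1/(2J)$ each, and otherwise assign it to a single index. Let $X_g$ be 1 on edges assigned to $g$, and $1/2$ on $R_{g-1}\cup R_g$, where $R_0=R_J=\emptyset$. The assignment probabilities can be chosen so that $\mathbb EX_g=x_g$.

By Lemma 5, we may assume that the reservoirs are rich on the core and that $\|\partial(x_g-X_g)\|=o(1)$. These errors vanish outside the core. Choose $\psi_g$ on $R_g$ with $|\psi_g|\le1/2$ and $\partial\psi_g=\sum_{i\le g}\partial(x_i-X_i)$. Then $X_g+\psi_g-\psi_{g-1}$ has degrees $b_g$.

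Summing over indices up to $g$ shows that the weighting $1/2+\psi_g$ of $R_g$ has integer degrees. Round it by integrality. Give the selected edges to $g$ and the rest of $R_g$ to $g+1$. ∎

**Lemma 8 (path systems).** Let $Z,U,A\subseteq V$ be disjoint, and let $H\subseteq\tilde G$ be $r$-regular on $(Z\cup U)^+\cup(U\cup A)^-$. Suppose $H[Z^+\cup A^-]$ is rich, and each $u\in U$ has $\Omega(d)$ arcs from $Z$ and $\Omega(d)$ arcs to $A$. Then $H$ decomposes into $r$ systems of disjoint directed $Z$–$A$ paths, each covering $Z\cup U\cup A$.

*Proof.* For some fixed $\rho>0$, the arcs inside $U$ have in- and out-degrees at most $(1-\rho)r$. Fix an integer $p>2/\rho$. We use $J=2\cdot p!$ classes, indexed by an ordering of $[p]$ and a sign.

Number the vertices of $U$ by distinct positive integers. Give each $u$ a uniform type in $[p]$, and let $\tau(u)$ be its number multiplied by a random sign. Put an arc $(u,v)$ inside $U$ into a uniform class subject to the following rule. If the types differ, the type of $v$ must immediately follow that of $u$ in the ordering. If they agree, the sign must be that of $\tau(v)-\tau(u)$.

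Each class $I_j$ is acyclic. By symmetry, an arc lies in $I_j$ with probability $1/J$. Given the choice at either end, this probability is at most $(1+2/p)/J$.

Write $r=\sum_jr_j$ with $r_j=r/J+O(1)$. By Lemma 5, we may assume $b_j=r_j-\deg_{I_j}\ge0$. We apply Lemma 7 with these demands to the arcs not inside $U$, with core $H[Z^+\cup A^-]$. The errors are
$$\hat b_j-\partial y_j=\partial\big((r_j/r)1_H-1_{I_j}-y_j\big).$$
In the definition of $y_j$, replace $r_j$ by $r/J$ and each degree in $I_j$ by its conditional expectation. This changes $y_j$ uniformly by $o(1)$, and makes $1_{I_j}+y_j$ a local weighting with expectation $1_H/J$. Core vertices carry no choices, so Lemma 5 makes the errors $o(1)$ in norm.

We obtain $r_j$-regular subgraphs decomposing $H$, each acyclic inside $U$. Split them into perfect matchings by König's theorem. Each matching is a path system as required. ∎

The next proof approximates sets by small random samples, in the spirit of Sapozhenko's container method.

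**Lemma 9 (disjoint matchings).** There is $\varepsilon_0=\varepsilon_0(\ell)>0$ with the following property. Let $D=\Omega(d)$. Consider $O(d)$ rich graphs $H_i$, each between two disjoint subsets of $V$ and so also a subgraph of $G$. Suppose that:

- $H_i$ has a fractional perfect matching $x_i$ with $\Omega(1/d)\le x_i\le1/D$ on all its edges;
- for all $i$ and $v$, at most $\varepsilon_0D$ of the graphs contain an edge of $H_i$ at $v$.

Then the $H_i$ have perfect matchings that are pairwise edge-disjoint in $G$.

*Proof.* Put $a=600\ell$, $\varepsilon_0=1/(4a^2)$ and $\pi=\sqrt{h\gamma}$. By (A1), $h\log N=o(\pi)$ and $\pi\log N=o(\gamma)$. Weights in $H_i$ refer to $x_i$. Let $P_i$ be the symmetric stochastic matrix given by $x_i$. The entries of $P_i^\ell$ are $O(h)$.

For a side $\sigma$ of $H_i$, let $E_\sigma(S)$ consist of the edges whose end on side $\sigma$ lies in $S$ and whose other end does not. For $R\subseteq V(H_i)$, put $S_R=\{v:P_i^\ell1_R(v)>\pi/2\}$. Fix a maximum-weight set $\Gamma=\Gamma(i,\sigma,R)\subseteq E_\sigma(S_R)$ subject to having weight at most $1/a$ at every vertex. Write $w$ for its weight. Call $\Gamma$ *large* if $R\ne\emptyset$ and $w\ge|R|\log N$.

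Independently reserve each edge $e$ for at most one index, choosing $i$ with probability $ax_i(e)$. These probabilities total at most $1/(4a)$. We claim that some outcome satisfies:

(i) in each $H_i$, all reserved edges together have weight at most $1/(2a)$ at each vertex;

(ii) each large $\Gamma(i,\sigma,R)$ contains a matching of more than $32\ell w$ edges reserved for $i$.

Each instance of (i) fails with probability $e^{-\Omega(d)}$, so the local lemma applies. Summing over possible maximal matchings, an instance of (ii) fails with probability at most
$$\sum_{j\le32\ell w}\frac{(aw)^j}{j!}e^{-aw+2j}\le(2e^2)^{32\ell w}e^{-aw/2}\le e^{-aw/3}.$$
Since $|\Gamma|=O(dw)$, conditioning on (i) multiplies this by $e^{o(w)}$. The sum over all large $\Gamma$ is then at most $O(d)\sum_{j\ge1}N^{j-aj/4}=o(1)$. This proves the claim.

Choose the matchings in turn. For $H_i$, forbid edges already used or reserved for another index. Forbidden edges have weight at most $1/a$ at each vertex, and none is reserved for $i$.

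Suppose Hall's condition fails for a set $X$, whose neighbourhood through allowed edges is $Y$. Put $S=X\cup Y$, and let $\tau$ be the weight of its cut. The set $E$ of edges from $X$ to outside $Y$ is entirely forbidden. Its weight exceeds that of the rest of the cut by $|X|-|Y|>0$, so it exceeds $\tau/2$. Replacing $S$ by its complement if necessary, we have $E=E_\sigma(S)$ with $|S|\le|V(H_i)|/2$. Lemma 4(b) gives $\tau=\Omega(\gamma|S|)$.

Since $\|P_i^\ell1_S-1_S\|_1\le2\ell\tau$, the set $B$ where these functions differ by more than $1/4$ has size at most $8\ell\tau$. Sample $R\subseteq S$ at rate $\pi$. By the inequalities of Markov and Chernoff, some sample has $|R|\le2\pi|S|$ and $\|P_i^\ell1_R-\pi P_i^\ell1_S\|_\infty<\pi/4$. Then $S_R\triangle S\subseteq B$.

The edges of $E$ missing $B$ are a candidate for $\Gamma(i,\sigma,R)$. Hence $w\ge\tau/2-|B|/a\ge\tau/4$, and $\Gamma$ is large. The matching in (ii) has more than $|B|$ edges, so one misses $B$ and lies in $E$. This edge is both forbidden and reserved for $i$, a contradiction. ∎

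The next argument follows the counting method of Rosenfeld and of Wanless and Wood.

**Lemma 10 (selection).** Consider finitely many independent random objects, some pairs of whose outcomes conflict. Suppose each object conflicts with at most $1/8$ others in expectation. A *load* is a sum of nonnegative contributions, one determined by each object. Suppose each given load has mean at most $1/8$, every contribution is $O(1/\kappa)$, and each object can contribute to $d^{O(1)}$ loads. Then some outcome has no conflicts and has all loads at most 1.

*Proof.* Let $p(S)$ be the probability that the objects in $S$ satisfy the conclusion. We prove $p(S\cup\{I\})\ge p(S)/2$ by induction on $|S|$. The induction hypothesis gives $p(S\setminus T)\le2^{|T|}p(S)$. In particular, the probability that $S$ is good and conflicts with $I$ is at most $p(S)/4$.

Let all contributions be at most $1/(2j)$, where $j=\Omega(\kappa)$ is an integer. If adding $I$ takes a load above 1, then the sum of the products of its contributions over ordered $j$-tuples of distinct objects of $S$ is at least $2^{-j}$. By Markov's inequality and independence, this happens with $S$ good with probability at most $2^j8^{-j}2^jp(S)$. Since $d^{O(1)}2^{-j}=o(1)$, the induction follows. ∎

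The last lemma combines thin random spanning trees, as used by Asadpour, Goemans, Mądry, Oveis Gharan and Saberi, with Sekanina's traversal of a tree.

**Lemma 11 (thin tour).** Fix a kernel $K$ and $\delta'>0$, and then fix a sufficiently small $\alpha>0$. Suppose that every vertex has $(\alpha+o(1))d$ neighbours in $X\subseteq V$, that $\tilde G[X^+\cup V^-]$ is rich, and that $\sum_{f\cap X\ne\emptyset}K(f,e)\le C\alpha$ for all $e$.

Then $G$ has a closed walk $\mathcal T$ with one marked visit to each vertex of $X$, such that consecutive marks are at most 6 steps apart, exactly one of these gaps is odd, and $\sum_{f\in\mathcal T}K(f,e)\le\delta'/d$ for all $e$.

*Proof.* Form a multigraph on $X$ with an edge of weight $1/(\alpha d^2)$ for each two-edge path of $G$ with ends in $X$. Its cuts are those of the symmetric matrix $T=\alpha^{-1}P^2|_{X\times X}$, whose row sums are $1+o(1)$.

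Suppose a nonempty $S$ with $|S|\le|X|/2$ has cut weight $\tau<1/(4\ell)$. Then $\langle1_S,T^\ell1_S\rangle\ge|S|/2$. The entries of $T^\ell$ are $O(h)$, so $|S|=\Omega(1/h)$. Extend $1_S$ from $X^+$ to $V^-$ by averaging over neighbours. Its variation on $\tilde G[X^+\cup V^-]$ is $(2+o(1))\tau$. Lemma 4(b) gives $\tau=\Omega(\gamma/h)\to\infty$, a contradiction.

We can therefore take a random spanning tree with edge probabilities at most $8\ell/(\alpha d^2)$. For each $e$, the sum of $K(f,e)$ over the underlying two-edge paths has mean at most $C\alpha/d$ and terms at most $C/(d\kappa)$. It exceeds $\delta'/(3d)$ with probability at most $(C\alpha/\delta')^{\delta'\kappa/C}\le N^{-3}$. Fix a tree for which this happens for no $e$.

Choose $u,v\in X$ adjacent in $G$. Follow the tree path from $u$ to $v$, making a depth-first tour of the subtree hanging at each of its vertices. In each subtree, mark vertices of even depth on their first visit and those of odd depth on their last. Consecutive marks are at most three tree edges apart, and each tree edge is used at most twice. Expand the tree edges into paths and close the walk with $vu$. ∎

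## 5. Proof of Theorem 3

Choose constants in the order
$$1\gg\omega\gg1/q\gg\delta\gg\delta'\gg1/t,$$
where $q$ is prime and $t$ is an integer. Constants $C_q$ may depend on $\omega$ and $q$, but not on $\delta,\delta',t$. The integer $\nu$, specified in Step 3, depends only on $L$. All random labellings are taken in outcomes given by Lemma 5 and Corollary 6.

### Step 1. The initial partition

Label each edge *hub* with probability $\omega$, *spare* with probability $\omega$, *oriented* with probability $1/2$, and *free* otherwise. Give the oriented edges uniform directions, forming a digraph $G_{\rm or}\subseteq\tilde G$.

Put each vertex in $V_1$ with probability $\omega$, and otherwise in $V_0$. Each vertex of $V_1$ receives a uniform point of the affine plane $\mathbb F_q^2$. Independently it receives a kind among $W,X_1,\dots,X_t,W'$, with probabilities proportional to $2t+\nu,4,\dots,4,2t$.

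For a line $\lambda$ of the plane, let $W_\lambda,X_{\lambda,i},W'_\lambda$ be the vertices of the respective kinds whose points lie on $\lambda$. Using exact sizes, arrange that
$$|W_\lambda|=(2t+\nu)m,\qquad |X_{\lambda,i}|=4m,\qquad|W'_\lambda|=2tm,$$
where $m=\omega N/(q(8t+\nu))+O(1)$ is a multiple of $6Lq$. Let $H_\lambda$ consist of the hub edges whose ends have distinct points on $\lambda$. These graphs are edge-disjoint.

All these vertex sets are balanced. The graph $H_\lambda$ gives regular pairs, with unit weights, on any two of the sets belonging to $\lambda$, possibly equal. On $W_\lambda$ and $W'_\lambda$ these pairs are $(1/C_q)$-rich. The free edges, the spare edges, $G_{\rm or}$ and $\tilde G$ likewise give regular pairs on these sets and on $V,V_0$. The arcs meeting $V_1$ have total $\Lambda(\cdot,e)$-weight at most $C\omega$ for each $e$.

If $d$ is odd, then $N$ is even. Split $V$ randomly into equal halves. The spare edges between them form a regular pair and so contain a perfect matching. Set it aside.

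A *hub* is a pair $g=(\lambda,i)$ with $i\in[t]$. There are $J=q(q+1)t$ hubs. Distribute $\lfloor d/2\rfloor$ colours among them, giving $r_g=d/(2J)+O(1)$ colours to $g$.

### Step 2. The ends of the wires

Define the kernels
$$K_0=\Lambda+\Theta\Lambda+\Theta\Lambda^2+\Theta\Lambda\Theta,\qquad K_1=\Lambda+\Theta\Lambda,\qquad K=K_0+(K_0+\Theta)K_1.$$
Each $X_g$ has density at most $1/t$, and the sampling in Step 1 supplies the hypotheses of Lemma 11. Let $\mathcal T_g$ be the resulting tour for $K$ and $\delta'$.

Starting just after the odd gap, divide the marks into blocks of $24L$ consecutive vertices. Permute each block uniformly and divide it into $6L$ quadruples. Number the quadruples in block order as
$$(a_j,a_j',b_j',b_j),\qquad j=1,\dots,m,$$
and read $j$ modulo $m$. Put $A_g=\{a_1,\dots,a_m\}$ and $B_g=\{b_1,\dots,b_m\}$.

These sets are balanced. Since $6L\ge3L+3$, Corollary 6 shows that the regular pairs between $X_g$ and $W'_\lambda$ pass to $A_g$ and $B_g$. Every vertex has $\Omega(d)$ arcs of $G_{\rm or}$ to $A_g$.

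### Step 3. Switches and wires

Order the colours of each hub cyclically, and let $c'$ follow $c$. The *switch* $(c,j)$ consists of a cycle $v_0\dots v_{2L-1}$, with indices modulo $2L$, and internally disjoint connecting paths, written $x\sim y$. Let $M_0$ be the perfect matching of the cycle containing $v_0v_1$, and let $M_1$ be the other one.

- The *active* colour $c$ receives $M_0$, paths $v_i\sim v_{-i}$ for $2\le i<L$, and paths
$$b_j'\sim v_0,\qquad v_1\sim b_j,\qquad a_{j+1}\sim v_L,\qquad v_{-1}\sim a'_{j+1}.$$
- The *passive* colour $c'$ receives $M_1$, its own paths $v_i\sim v_{-i}$ for $1\le i<L$, and paths $a_j'\sim v_0$ and $v_L\sim b_j'$.

The active edges form two *strands*: a $b_j'$–$b_j$ path and an $a_{j+1}$–$a'_{j+1}$ path. The passive edges form one strand, from $a_j'$ to $b_j'$.

*Flipping* the switch exchanges the colours of $M_0$ and $M_1$. The active strands become a $b_j'$–$a'_{j+1}$ path and an $a_{j+1}$–$b_j$ path, together covering the same vertices as before. The passive strand remains an $a_j'$–$b_j'$ path on the same vertices.

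**A random switch.** Choose independent uniform neighbours $w,v_0$ of $b_j'$, and a uniform neighbour $v_L$ of $w$. Form the cycle from two independent bypasses of $v_0,b_j',w,v_L$.

Each path $x\sim y$ is an independent detour of a *guide walk* from $x$ to $y$. The guide walks run along the cycle, the edge $b_j'v_0$, and the stretch of $\mathcal T_g$ spanned by the blocks of quadruples $j$ and $j+1$. Pad them by backtracking to have length $R$ or $R+1$, where $R$ is a sufficiently large even constant depending only on $L$.

There is one exception. For $j<m$ the guide walks from $a_{j+1}$ and $a'_{j+1}$ are even. For $j=m$ they cross the odd gap, and we give them lengths $R-1$ and $R+1$.

Thus each strand has an even length independent of $j$. Let $\nu$ be the sum of the numbers of interior vertices of the three strands. The switch is bipartite. Its vertices in $X_g$ all lie on one side, except that for $j=m$ the vertices $a_1,a_1'$ lie on the other.

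Call the outcome *valid* if all its edges lie in $H_\lambda$ and its vertices other than the prescribed ends are distinct and lie in $W_\lambda$. By conclusion 3 of Lemma 5 in Step 1, each bounded walk with ends in $W_\lambda\cup X_g$ has a detour in $H_\lambda$ with interior in $W_\lambda$ with probability at least $1/C_q$. Apply this to the guide walks and to $b_j'w$, noting that $\Pr(w\in W_\lambda)\ge1/C_q$. Use Cauchy–Schwarz for the two bypasses. Coincidences have probability $o(1)$, so validity has probability at least $1/C_q$. Condition each switch on being valid.

**Choosing all switches.** Each step of the tour belongs to at most $C$ stretches. By (A2) and (D2), for every colour $c$ of $g$,
$$\sum_j\Pr\big(e\in\text{switch }(c,j)\big)\le C_q\Big(\frac{1_{e\cap X_g\ne\emptyset}}d+\sum_{f\in\mathcal T_g}K_0(f,e)\Big).\tag{4}$$
Here $\Lambda$ accounts for detours along the tour, and $\Theta\Lambda$ for the cycle and for detours along $b_j'v_0$. The term $\Theta\Lambda^2$ accounts for detours along the cycle, and $\Theta\Lambda\Theta$ for the end edges of detours at the cycle. The first term in the bracket is at most $\sum_{f\in\mathcal T_g}\Theta(f,e)$.

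Fix a line $\lambda$. Two of its switches conflict if they share an edge, or if they involve a common colour and share a vertex of $W_\lambda$. Let $F_c$ be the multiset of edges in switches involving $c$. By (4) and the choice of the tours:

- a given edge lies in at most $C_q(\delta'+1/t)$ switches in expectation;
- a given vertex of $W_\lambda$ lies in at most $C_q(\delta'+1/t)$ switches involving $c$ in expectation;
- $\mathbb E\sum_{f\in F_c}K_1(f,e)\le C_q\delta'/d$.

Switches have at most $C$ edges. Lemma 10 therefore gives a conflict-free choice in which every vertex of $W_\lambda$ lies in at most $\delta d$ switches, and
$$\sum_{f\in F_c}K_1(f,e)\le\delta/d\qquad\text{for all }c,e.\tag{5}$$

In each colour $c$, the strands join into $m$ disjoint *wires*. The $j$th wire runs from $a_j$ through $a_j'$ and $b_j'$ to $b_j$. The wires cover $X_g$ and a set $W_c\subseteq W_\lambda$ of size $\nu m$.

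### Step 4. Making the colours of a hub cover the same set

Put $S_c=W_\lambda\setminus W_c$, so $|S_c|=2tm$. We first show that the regular pairs survive the removal of the wires.

Let $\Delta_c$ consist of all switch edges of the line and all edges meeting $W_c$. By (5),
$$\sum_{f\in\Delta_c}\Lambda(f,e)\le2\delta\qquad\text{for all }e.\tag{6}$$
Since $\Lambda$ is symmetric, the randomised bypass of any edge meets $\Delta_c$ with probability at most $2\delta$. It starts at a uniform neighbour, so every vertex has at most $2\delta d$ neighbours in $W_c$. Hence vertices of $S_c\cup W_\lambda'$ lose at most $C\delta d$ edges when $\Delta_c$ is deleted. By (D2), the remaining graphs on $(S_c,S_c)$, $(W_\lambda',S_c)$ and $(S_c,W_\lambda')$ are still $(1/C_q)$-rich.

Next we claim that
$$\|(1_{W_c}-\nu m/N)^\pm\|_*\le C\delta.\tag{7}$$
Let $T$ be the set of vertices in a fixed position on the wires. Put alternating weights $\pm d$ on suitable lifts of the wire segments from $T$ to $A_g$. The boundary $\partial$ of this weighting is $1_T^+-1_{A_g}^\sigma$, where the side $\sigma$ depends on the position. By (3) and (5), its $*$-norm is at most $\delta$. Now $A_g$ is balanced, $m/N\le\delta$, and $1_V^+-1_V^-=\partial1$ has $*$-norm at most $C$. Thus $\|(1_T-m/N)^+\|_*\le C\delta$. The minus side is symmetric. Summing over the $\nu$ positions in $W_\lambda$ proves (7).

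By (3), (6), (7) and the degree bounds, each of the three remaining graphs has error at most $C_q\delta$ in the definition of a regular pair, with its original value of $p$. Lemma 4 corrects the weights within $[1/2,2]$. So all three are regular pairs.

Give the vertices of $W_\lambda\cup W_\lambda'$ new uniform labels in $[2t]$. Using exact sizes, partition $W_\lambda'$ into sets $Y_g,Z_g$ of size $m$, two for each hub of the line. Likewise partition each $S_c$ into layers $S_{c,1},\dots,S_{c,2t}$ of size $m$. For every $c$, the layer of a vertex differs by at most one from its original label.

The sets $Y_g,Z_g$ are balanced. In $G_{\rm or}$, the pair $(Z_g,A_g)$ is regular, and every vertex receives $\Omega(d)$ arcs from $Z_g$.

Decompose the complete graph on $[2t]$ into Hamilton paths $\pi_1,\dots,\pi_t$, using Walecki's construction. For a colour $c$ of $g=(\lambda,i)$, consider the sequence
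$$B_g,\ Y_g,\ S_{c,\pi_i(1)},\ \dots,\ S_{c,\pi_i(2t)},\ Z_g.$$
By Corollary 6, consecutive sets form regular pairs in $H_\lambda$ that avoid all switch edges. Their weighted degrees are at least $(1-1/q-o(1))\omega dm/N$. So they have fractional perfect matchings as in Lemma 9, with
$$D=\frac{\omega dm}{4N}\ge\frac{\omega^2d}{36qt}.$$

A graph between layers $a,b$ can share edges only with graphs whose layer indices are within two of $a,b$. Each pair of indices is used by one hub, once per colour. A graph meeting $Y_g$ or $Z_g$ shares edges only with at most two graphs per colour of $g$. Thus each graph shares edges with at most $25\max_g r_g\le25d/(q^2t)\le\varepsilon_0D$ graphs.

Lemma 9 supplies edge-disjoint perfect matchings for all the pairs. Append them to the wires. Every colour of $g$ now consists of $m$ disjoint paths from $A_g$ to $Z_g$, each beginning with a wire. They cover exactly $W_\lambda\cup X_g\cup Y_g\cup Z_g$. Let $U_g$ be the complement of this set. The sets $U_g$ are balanced, have equal sizes, and contain $V_0$.

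### Step 5. Using all remaining edges

Let $G'$ consist of the uncoloured edges outside the matching set aside. It contains all free and oriented edges. Let $b_g$ equal $r_g$ on $(Z_g\cup U_g)^+\cup(U_g\cup A_g)^-$, and zero elsewhere. Then
$$\deg_{G'}(v)=\sum_g\big(b_g(v^+)+b_g(v^-)\big).$$

**Orientation.** We extend $G_{\rm or}$ to an orientation of $G'$ with degrees $\sum_gb_g$ in $\tilde G$. The required out-degree is $\deg_{G'}/2+\varphi$, where
$$\varphi=\tfrac12\sum_gr_g(1_{Z_g}-1_{A_g}).$$
Let $x^0$ be $1/2$ on the arcs of $G_{\rm or}$ and $-1/2$ on their reverses. This weighting was local with mean zero in Step 1, so we may assume $\|\partial x^0\|=o(1)$.

The function $\xi=(\varphi^++\varphi^-)/d-\partial x^0$ has sum zero and satisfies $\xi(v^+)=\xi(v^-)$. The sets $Z_g,A_g$ are balanced and equally large, and each vertex lies in at most $q+1$ of them. Hence $\|\xi\|\le1/t+o(1)$.

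Solve $\partial\psi=\xi$ on the free edges by Lemma 4, and replace $\psi(u,v)$ by $(\psi(u,v)-\psi(v,u))/2$. This preserves $\partial\psi$. Now $1/2+x^0+\psi$ is a fractional orientation of $G'$ with the required out-degrees. Round it by integrality in the vertex–edge incidence graph. From now on, regard the oriented $G'$ as a subgraph of $\tilde G$.

**Division among the hubs.** With probability $1/10$, offer each arc of $G_{\rm or}$ to a uniform hub $g$. The hub accepts it if it goes from $Z_g$ to $U_g\cup A_g$, or from $U_g$ to $A_g$. Give every still unassigned arc inside $V_1$ to a uniform hub $g$ for which both ends lie in $U_g$. At least $J/2$ hubs qualify, since only $q+1$ lines pass through a point.

All assigned arcs meet $V_1$, and each arc goes to a given hub with probability at most $3/J$. By Lemma 5, each vertex of $\tilde G$ gets at most $(1/40+2\omega+o(1))d/J<r_g$ arcs for $g$. Each copy of a vertex of $V_1$ keeps at least $d/5$ unassigned arcs.

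Apply Lemma 7 to the unassigned arcs and the residual demands, with core on $V_0^+\cup V_0^-$. The core contains $G_{\rm or}[V_0]$, so it is $(1/C)$-rich. The weights $y_g$ are at most $3/J$. Let $x_g$ be $y_g$ plus the indicator of the arcs already assigned to $g$. The error to be checked is
$$\hat b_g-\partial x_g=\Big(\hat b_g-\frac1J\sum_{g'}\hat b_{g'}\Big)-\partial\Big(x_g-\frac{1_{G'}}J\Big),$$
and it vanishes outside the core.

The first term has $*$-norm $o(1)$, because the sets involved are balanced and equally large. It is also $o(1)$ on the core. The weighting in the second term is supported on arcs meeting $V_1$. By (3) and Lemma 5, that term has $*$-norm at most $C\omega/J$, and absolute value at most $C\omega/J$ on the core. Since $\omega$ is small, Lemma 7 applies.

We obtain a decomposition of $G'$ into graphs with degrees $b_g$. The accepted arcs of $G_{\rm or}$ ensure that each satisfies Lemma 8 with the sets $Z_g,U_g,A_g$. Give its $r_g$ path systems to the $r_g$ colours of $g$.

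Every edge outside the matching set aside is now coloured, and every colour is a 2-factor. Each of its cycles passes through $A_g$, and therefore contains a wire.

### Step 6. Merging the cycles

Process the switches one at a time. Flip a switch exactly when its two active strands lie on different cycles of the active colour. The switches are edge-disjoint, so each is intact when its turn comes.

A flip merges those two cycles. In the passive colour it replaces a path by another with the same ends and vertices. Thus, in every colour, the partition of $V$ into cycles only becomes coarser. After switch $(c,j)$ is processed, quadruples $j$ and $j+1$ lie on one cycle of colour $c$. Every original cycle contained a quadruple, so at the end each colour is a Hamilton cycle of $G$.

For $\tilde G$, lift the colouring from the end of Step 5, together with the matching set aside. Every lifted cycle contains a lifted wire. Each switch is bipartite, so it lifts to two disjoint switches. Write $j^+$ and $j^-$ for the lifts of wire $j$ starting at $a_j^+$ and $a_j^-$. By the parities in Step 3, the lifted switches link these wires in the single cyclic order
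$$1^+,2^+,\dots,m^+,1^-,2^-,\dots,m^-.$$
The same procedure therefore makes every colour a Hamilton cycle of $\tilde G$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
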